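\documentclass[11pt,reqno]{amsart}
\usepackage{amsmath,amsthm,amssymb,fullpage,times}
\usepackage[shortlabels]{enumitem}
\usepackage{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{claim}[theorem]{Claim}
\newtheorem{fact}[theorem]{Fact}
\newtheorem{definition}[theorem]{Definition}
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb{R}}
\newcommand{\Exp}{\mathbb{E}}
\newcommand{\Cov}{\mathrm{Cov}}
\newcommand{\Var}{\mathrm{Var}}
\newcommand{\Ent}{\mathrm{Ent}}
\newcommand{\diag}{\mathrm{diag}}
\newcommand{\tr}{\mathrm{tr}}
\newcommand{\dist}{\mathrm{dist}}
\newcommand{\Id}{\mathrm{I}}
\newcommand{\Tmix}{T_{\rm mix}}
\newcommand{\sS}{\mathsf{S}}
\newcommand{\sP}{\mathsf{P}}
\newcommand{\sD}{\mathsf{D}}
\newcommand{\sL}{\mathsf{L}}
\newcommand{\cF}{\mathcal{F}}
\newcommand{\cY}{\mathcal{Y}}
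\newcommand{\cT}{\mathcal{T}}
\newcommand{\cI}{\mathcal{I}}

\title{On sampling Spin-Glasses on arbitrary graphs}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
A spin-glass is an Ising model whose couplings are random and centred. On a graph of maximum degree
$\Delta$, sampling with worst-case couplings becomes intractable at inverse temperature $\beta$ of
order $1/\Delta$. With random couplings one expects cancellations to keep the problem easy up to
$\beta$ of order $1/\sqrt{\Delta}$. This has been established for graphs of large degree and for
sparse random graphs. For general graphs of bounded degree it has remained open.

We show that it holds on \emph{every} graph. Let $G$ be any $n$-vertex graph of maximum degree
$\Delta\geq\Delta_0(\varepsilon)$, with independent standard Gaussian couplings. With probability at
least $1-1/n$, Glauber dynamics mixes in $n^{C(\varepsilon)}$ steps, simultaneously for all
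$\beta\leq\frac{1-\varepsilon}{4\sqrt{\Delta}}$ and all external fields. The exponent does not depend
on $\Delta$, and we show that it cannot be replaced by $1+o_{\Delta}(1)$. For $\pm1$ couplings the
same holds with $1/\sqrt{8\pi}$ in place of $1/4$.

We build on the combination of stochastic localisation, buffered blocks and weighted matrix norms that
Efthymiou and Zampetakis use for $G(n,d/n)$. Two new ingredients remove the need for tree-like
structure. The first is that the interaction matrix of any graph is dominated by a diagonal matrix
whose entries are $(2+o(1))\sqrt{\Delta}$ outside a sparse set of vertices. The second is a nested
family of blocks, which we integrate out one level at a time while preserving log-concavity.
\end{abstract}

\maketitle
\setcounter{tocdepth}{1}
\tableofcontents

\section{Introduction}\label{sec:Intro}

\emph{Spin-glasses} are the standard examples of Gibbs distributions with frustration. They were
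introduced by Edwards and Anderson \cite{EA75} to describe disordered magnets, and they now serve as
benchmarks for average-case sampling, optimisation and inference.

Let $G=(V,E)$ be a graph on $n$ vertices. For a symmetric $V\times V$ matrix $A$ and an
\emph{external field} $h\in\R^V$, let
\begin{align}\label{eq:Gibbs}
\mu_{A,h}(\sigma)&\propto\exp\left(\tfrac12\langle\sigma,A\sigma\rangle+\langle h,\sigma\rangle\right)
&\forall\,\sigma\in\{\pm1\}^V\enspace.
\end{align}
Given independent random \emph{couplings} $\{J_e\}_{e\in E}$, the \emph{interaction matrix} $J$ has
entry $J_{\{u,v\}}$ at position $(u,v)$ when $\{u,v\}\in E$, and zero elsewhere. The spin-glass on $G$
at inverse temperature $\beta\geq0$ is $\mu_{\beta J,h}$. With standard Gaussian couplings, the
complete graph gives the Sherrington--Kirkpatrick (SK) model, and a box of $\mathbb{Z}^d$ gives the
Edwards--Anderson model.

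We sample using \emph{Glauber dynamics}. At each step, this chain picks a uniformly random vertex and
redraws its spin from the conditional distribution given the other spins. The \emph{mixing time}
$\Tmix$ is the number of steps needed to come within total variation distance $1/4$ of equilibrium
from the worst initial state.

Suppose that $G$ has maximum degree $\Delta$. If an adversary chooses couplings in $[-1,1]$, then the
dynamics mixes rapidly when $\Delta\tanh\beta<1$, by Dobrushin's condition, while sampling is NP-hard
when $(\Delta-1)\tanh\beta>1$ \cite{SlySun,GSV}. If the couplings are random, then the field that a
vertex receives from its neighbours is typically of order $\beta\sqrt{\Delta}$, rather than
$\beta\Delta$. This leads to the question that we study.
\begin{quote}
\emph{Is randomness of the couplings enough, on its own, for polynomial mixing at
$\beta=\Theta(1/\sqrt{\Delta})$? That is, can the graph be chosen by an adversary?}
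\end{quote}

We answer this question in the affirmative. We say that the couplings are \emph{Gaussian-dominated}
if they are independent and $\Exp f(J_e)\leq\Exp f(g)$ for every edge $e$ and every convex
$f:\R\to\R$, where $g$ is a standard Gaussian. Our main result is as follows.

\begin{theorem}\label{thm:Main}
For any $\varepsilon\in(0,1)$ there exist $C=C(\varepsilon)$ and $\Delta_0=\Delta_0(\varepsilon)$ such
that for $\Delta_0\leq\Delta\leq n$ the following is true:

Let $G=(V,E)$ be any graph on $n$ vertices with maximum degree at most $\Delta$, equipped with
Gaussian-dominated couplings. With probability at least $1-1/n$ over the couplings, for all
\[
0\leq\beta\leq\frac{1-\varepsilon}{4\sqrt{\Delta}}\qquad\text{and all}\qquad h\in\R^V\enspace,
\]
Glauber dynamics for $\mu_{\beta J,h}$ satisfies $\Tmix\leq n^{C}$.
\end{theorem}

We assume nothing about girth, expansion or volume growth. The degree may grow with $n$, and the field
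may be chosen after seeing the couplings. Graphs of degree less than $\Delta_0$ are covered by taking
$\Delta=\Delta_0$. Hence, there is an absolute constant $c>0$ such that $\beta\leq c/\sqrt{\Delta}$
suffices for every $\Delta$.

Standard Gaussians are Gaussian-dominated. So are uniform $\pm\sqrt{2/\pi}$ couplings, by Jensen's
inequality and the identity $\sqrt{2/\pi}\cdot\mathrm{sign}(g)=\Exp[g\mid\mathrm{sign}(g)]$. Thus, for
uniform $\pm1$ couplings, Theorem~\ref{thm:Main} applies whenever
$\beta\leq(1-\varepsilon)/\sqrt{8\pi\Delta}$, where $1/\sqrt{8\pi}>0.199$.

On $G(n,d/n)$ the mixing time is $n^{1+O(1/\sqrt d)}$ \cite{EZ26}. Our second result shows that no
bound of this form holds on general graphs.

\begin{theorem}\label{thm:Lower}
For any $b>0$ there exists $c=c(b)>0$ such that for any integer $\Delta\geq20$ the following is true:

For all large $n$ there is a graph on $n$ vertices with maximum degree $\Delta$ for which, with
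standard Gaussian couplings, $\beta=b/\sqrt{\Delta}$ and $h=0$, we have $\Tmix\geq n^{1+c}$ with
probability $1-o(1)$.
\end{theorem}

The order $1/\sqrt{\Delta}$ in Theorem~\ref{thm:Main} cannot be improved either, since the SK model
mixes exponentially slowly when $\beta\sqrt n$ is a large constant \cite{Sellke}. We do not claim that
the constant $1/4$ is optimal. It is the constant that the spectral condition below gives on the
complete graph, while the threshold conjectured for sparse random graphs corresponds to the constant
$1$ \cite{LMRW}.

\subsubsection*{Related Work:}
Glauber dynamics for $\mu_{A,h}$ mixes rapidly under the \emph{spectral condition}
$\lambda_{\max}(A)-\lambda_{\min}(A)<1$. This is due to Bauerschmidt and Bodineau \cite{BB19}, Eldan,
Koehler and Zeitouni \cite{EKZ}, and Anari et al.\ \cite{AJKPV}; see also Chen and Eldan \cite{CE}.
Bandeira and van Handel \cite{BvH} show that
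$\|J\|_2\leq(2+\varepsilon)\sqrt{\Delta}+O_{\varepsilon}(\sqrt{\log n})$ with high probability.
Together, these results give the range of $\beta$ in Theorem~\ref{thm:Main} when $\Delta\gg\log n$. For
bounded $\Delta$ the spectral condition fails. For instance, a large box of $\mathbb{Z}^d$ contains
regions where all the couplings are positive, and these produce eigenvalues of order $\Delta$.

For bounded (expected) degree, rapid mixing at the scale $1/\sqrt{\Delta}$ has been obtained for
\emph{random} graphs. Anari, Koehler and Vuong \cite{AKV} treat random regular graphs with $\pm1$
couplings and reach the constant $0.295$. Liu, Mohanty, Rajaraman and Wu \cite{LMRW} treat $G(n,d/n)$
with $\pm1$ couplings and reach $0.17$. Efthymiou and Zampetakis \cite{EZ26} treat $G(n,d/n)$ with
Gaussian couplings and reach $1/4$. For the SK model, the constant has recently been raised to $1/2$
and slightly beyond \cite{Wang,BLO}, and at zero field to $1$ \cite{OpenAI}; see also \cite{DHMR}.
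We do not improve the constants for these particular graphs.

On lattices, the dynamics of disordered systems was studied by Guionnet and Zegarlinski \cite{GZ} and
by Cesi, Maes and Martinelli \cite{CMM}. The usual way to verify their hypotheses is a comparison with
percolation, which ignores the signs of the couplings and requires $\beta=O(1/\Delta)$. To our
knowledge, $\beta=O(1/\Delta)$ was also the best range known for general graphs of bounded degree.
The analogous question where the \emph{fields} are random and strong is studied in
\cite{HLPRW,Han}. The mechanism there is different, as most spins are nearly frozen.

\subsubsection*{Block Partitions beyond Random Graphs:}
Our starting point is the strategy of \cite{EZ26}, which refines that of \cite{LMRW}. One gives each
vertex a weight, and encloses the rare heavy vertices in blocks, behind a buffer of light ones. A
diagonally weighted matrix norm shows that the heavy vertices have little effect on the boundary of
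their block. Stochastic localisation then treats the rest of the graph as though the spectral
condition were true. Buffered blocks go back to Dyer, Flaxman, Frieze and Vigoda \cite{DFFV}.

In \cite{EZ26,LMRW} the randomness of the graph is used throughout. The blocks are trees or
unicyclic, their covariances are bounded by products along paths, and the spectrum of the bulk is
obtained from the non-backtracking matrix. We keep the strategy and replace each of these
ingredients.

\subsection*{Notation}
We write $|x|$ for the Euclidean norm, $\|\cdot\|_2$ for the operator norm, and $\preceq$ for the
positive semidefinite order. For a vector $x$, both $x^2$ and $x_+=\max\{x,0\}$ are taken entrywise.
The covariance matrix of $\mu_{A,h}$ is $\Cov(A,h)$.

We let $\Gamma=G^2$ be the graph that joins distinct vertices at distance at most $2$ in $G$. Its
degrees are at most $\Delta^2$. From Section~\ref{sec:Weights} on, \emph{paths, components and
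neighbours refer to $\Gamma$}, unless we say otherwise. For $U\subseteq V$, the set $N[U]$ consists of
$U$ and its neighbours. A set is \emph{separated} if it is independent in $\Gamma$.

\section{Approach}\label{sec:Approach}

This section is an informal overview. Nothing in it is used in the proofs.

\subsection*{From Mixing to Covariance}
Adding a diagonal matrix to $A=\beta J$ does not change the Gibbs distribution. Suppose that $\Lambda$
is diagonal and $-\Lambda\preceq A\preceq\Lambda$. Then $A+2\Lambda$ is positive definite, and we can
use it to drive a stochastic localisation process that ends at a product measure. The process retains
a $1/\mathrm{poly}(n)$ fraction of the entropy provided that
\begin{align}\label{eq:Goal}
\|\Lambda^{1/2}\,\Cov(tA,h)\,\Lambda^{1/2}\|_2=O(\log n)\qquad\forall\,t\in[0,1],\ h\in\R^V\enspace.
\end{align}
So we have two tasks: to choose $\Lambda$, and to prove \eqref{eq:Goal}.

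\subsection*{Contribution 1: Vertex Weights}
In \cite{EZ26} the weight of a vertex is determined by the couplings at that vertex, and a diagonal
shift for the blocks comes from the Ihara--Bass formula. On a general graph, large eigenvalues need not
be visible locally. Consider an expander of large girth with all its couplings equal to $+1$. It has
eigenvalue $\Delta$, yet each small ball has the same spectrum as it has under random signs.

We therefore obtain the weights by duality, and use them as the shift $\Lambda$ as well. A Gaussian
comparison of van Handel \cite{vH} bounds the process $\langle x,Jx\rangle$ by a process
$\sum_v\xi_vx_v^2$ with $\xi_v\lesssim2\sqrt{\Delta}$ for most $v$. He uses it to bound $\Exp\|J\|_2$.
We apply it with a penalty that is dual to the sparsity we want. A Grothendieck--Pietsch type argument
then converts the resulting inequality for quadratic forms into a diagonal matrix that dominates $J$,
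without losing the leading constant $2$. Grothendieck--Pietsch factorisation was used to regularise
sparse random graphs by Le, Levina and Vershynin \cite{LLV}.

\subsection*{Contribution 2: Nested Blocks}
A cluster of heavy vertices of total weight $w$ needs a buffer of depth about $\log w$. When $G$ has
exponential growth and $w$ is large, this buffer contains far more than $w$ other heavy vertices. So we
cannot treat it as one defect, and we cannot make it free of defects. Instead, we sort the clusters
into levels according to their weight. The depth of a buffer is measured after the blocks of lower
levels have been contracted. Multiscale treatments of rare regions are classical on $\mathbb{Z}^d$,
e.g., see Fr\"ohlich and Imbrie \cite{FI}. Our construction needs no bound on the volume growth.

\subsection*{Matrix Norms for the Buffers}
As in \cite{BB19}, we trade the light spins for continuous variables whose law, given the heavy spins,
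is strongly log-concave. We integrate out the blocks one level at a time. Integrating continuous
variables preserves strong log-concavity, by the Brascamp--Lieb inequality. Summing over the heavy
spins of a block does not, but the loss is governed by their influence across the buffer. As in
\cite{EZ26}, we bound this influence by conjugating with a diagonal matrix that grows geometrically
with the distance. Since there are no trees to sum over, we do so in the Euclidean norm, in the manner
of Combes and Thomas \cite{CT} and of Helffer and Sj\"ostrand \cite{HS}. The losses are summable over
the levels, and \eqref{eq:Goal} follows.

\section{Rapid Mixing using Stochastic Localisation}\label{sec:SL}

For $f\geq0$, let $\Ent_\mu(f)=\mu(f\log f)-\mu(f)\log\mu(f)$. We use stochastic localisation through
the following result of Chen and Eldan \cite[Proposition 39 and Lemma 40]{CE}. See
\cite[Section 2]{LMRW} for this formulation.

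\begin{fact}\label{fact:SL}
Let $M$ be positive definite, and suppose that $\|M^{1/2}\Cov(tM,h')M^{1/2}\|_2\leq q$ for all
$t\in[0,1]$ and $h'\in\R^V$. Then for every $h\in\R^V$ there is a random product measure $\nu$ on
$\{\pm1\}^V$ such that $\Exp[\nu]=\mu_{M,h}$ and
$\Exp[\Ent_\nu(f)]\geq e^{-q}\,\Ent_{\mu_{M,h}}(f)$ for all $f\geq0$.
\end{fact}

We say that a diagonal matrix $\Lambda$ with positive entries \emph{dominates} $A$ if
$-\Lambda\preceq A\preceq\Lambda$. Equivalently, $\|\Lambda^{-1/2}A\Lambda^{-1/2}\|_2\leq1$.

\begin{lemma}\label{lem:Mixing}
Let $A$ be symmetric with zero diagonal, let $\Lambda$ dominate $A$, and let
$a=\frac12\sum_{u,v}|A_{uv}|$. Suppose that $\|\Lambda^{1/2}\Cov(tA,h')\Lambda^{1/2}\|_2\leq q$ for all
$t\in[0,1]$ and $h'\in\R^V$. Then, for every $h$, Glauber dynamics for $\mu_{A,h}$ satisfies
\[
\Tmix\leq\lceil n\log(8n)\rceil+\lceil n\,e^{3q}\log(200(1+a))\rceil\enspace.
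\]
\end{lemma}

Lemma~\ref{lem:Mixing} is a standard consequence of Fact~\ref{fact:SL}. We give the proof in
Appendix~\ref{sec:Standard}.

\section{Vertex Weights \& Block Partitions of Arbitrary Graphs}\label{sec:Weights}

In Sections~\ref{sec:Weights}--\ref{sec:PartitionProof}, $G$ is a graph on $n$ vertices with maximum
degree at most $\Delta$, where $3\leq\Delta\leq n$. We set
\[
m=\lceil\log n/\log\Delta\rceil\enspace.
\]
An \emph{$m$-walk} is a sequence of $m$ vertices in which consecutive vertices are equal or adjacent
in $\Gamma$. We identify a walk with its set of vertices.

\begin{definition}[Vertex weights]\label{def:Weights}
Let $\theta\in(\frac14,\frac12)$. A \emph{$\theta$-weighting} is a diagonal matrix $\Lambda$ with
entries $\Lambda_v\geq\theta$. Vertex $v$ is \emph{heavy} if $\Lambda_v>\theta$, and \emph{light}
otherwise. For $U\subseteq V$, let $w(U)$ be the sum of $\Lambda_v$ over the heavy vertices $v\in U$.
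The weighting is \emph{$C_0$-sparse} if, for every $m$-walk $P$,
\begin{enumerate}[(a)]
\item $w(S)\leq C_0\,(\log n)/\sqrt{\Delta}$ for every separated set $S\subseteq P$,
\item $w(N[P])\leq C_0\log n$.
\end{enumerate}
\end{definition}

\begin{theorem}\label{thm:Weights}
For any $\varepsilon\in(0,1)$ there exist $C_0,\Delta_0$ such that for $\Delta\geq\Delta_0$ and
$\theta=\frac12-\frac{\varepsilon}{4}$ the following is true:

If the couplings are Gaussian-dominated, then with probability at least $1-1/n$ there is a
$C_0$-sparse $\theta$-weighting that dominates $\frac{1-\varepsilon}{4\sqrt{\Delta}}\cdot J$.
\end{theorem}

The proof of Theorem~\ref{thm:Weights} is in Section~\ref{sec:WeightsProof}. It is the only part of
the proof of Theorem~\ref{thm:Main} that uses the randomness of the couplings.

\subsubsection*{Nested Block Partition:}
For $X,K\subseteq V$ and $v\in V$, let $\dist_X(K,v)$ be the minimum of $\#\{i\geq1:v_i\notin X\}$
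over all paths $v_0,\dots,v_j$ with $v_0\in K$ and $v_j=v$. In words, entering a vertex of $X$ is free.
The function $\psi=\dist_X(K,\cdot)$ changes by at most $1$ along an edge of $\Gamma$. It takes a
constant value $\psi(Y)$ on each component $Y$ of $X$, and
\begin{align}\label{eq:PsiComp}
\psi(Y)\leq\psi(u)\leq\psi(Y)+1\qquad\forall\,u\in N[Y]\enspace.
\end{align}

\begin{definition}[$R$-Block Partition]\label{def:Partition}
Let $R\geq1$ and let $\Lambda$ be a $\theta$-weighting. An \emph{$R$-block partition} consists of a
partition of the heavy vertices into \emph{cores}, a \emph{level} in $\{0,\dots,\ell-1\}$ for each
core, and integers $r_0,\dots,r_{\ell-1}$. Starting from $X_0=\emptyset$, define the \emph{block} of a
core $K$ of level $k$, and the set $X_{k+1}$, by
\[
Q(K)=\{v:\dist_{X_k}(K,v)\leq r_k\},\qquad
X_{k+1}=X_k\cup\bigcup\nolimits_{K\text{ of level }k}Q(K)\enspace.
\]
Let $W_k$ be the maximum of $w(K)$ over the cores of level $k$, with $W_k=0$ if there are none. We
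require that for every $k$:
\begin{enumerate}
\item the sets $N[Q(K)]$, for $K$ of level $k$, are pairwise disjoint,\label{itm:Disjoint}
\item each of these sets is disjoint from $N[K']$, for every core $K'$ of level greater than
$k$,\label{itm:Higher}
\item $r_k\geq R\cdot\big(k+1+\log(1+W_k)\big)$.\label{itm:Deep}
\end{enumerate}
The \emph{cost} of the partition is $\sum_kW_k$.
\end{definition}

\begin{theorem}\label{thm:Partition}
For any $R,C_0\geq1$ there exists $\Delta_0$ such that, for $\Delta\geq\Delta_0$, every $C_0$-sparse
$\theta$-weighting admits an $R$-block partition of cost at most $(4C_0+2)\log n$.
\end{theorem}

\begin{theorem}\label{thm:Cov}
For any $\theta\in(\frac14,\frac12)$ there exist $R,C_1\geq1$ such that the following is true:

Let $A$ be a symmetric matrix supported on the edges of $G$. Let $\Lambda$ be a $\theta$-weighting
that dominates $A$ and admits an $R$-block partition of cost $W$. Then
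\[
\|\Lambda^{1/2}\,\Cov(A,h)\,\Lambda^{1/2}\|_2\leq C_1(1+W)\qquad\forall\,h\in\R^V\enspace.
\]
\end{theorem}

We prove Theorem~\ref{thm:Cov} in Section~\ref{sec:CovProof} and Theorem~\ref{thm:Partition} in
Section~\ref{sec:PartitionProof}.

\section{The Bound on the Mixing Time - Proof of Theorem~\ref{thm:Main}}

Let $\theta=\frac12-\frac{\varepsilon}{4}$. Take $C_0\geq1$ from Theorem~\ref{thm:Weights}, take
$R,C_1$ from Theorem~\ref{thm:Cov}, and take $\Delta_0$ large enough for
Theorems~\ref{thm:Weights} and~\ref{thm:Partition}. These constants depend only on $\varepsilon$.

With probability at least $1-1/n$, the weighting $\Lambda$ of Theorem~\ref{thm:Weights} exists. It
dominates $t\beta J$ for all $t\in[0,1]$ and all $\beta$ in the range of Theorem~\ref{thm:Main}. By
Theorems~\ref{thm:Partition} and~\ref{thm:Cov}, the hypothesis of Lemma~\ref{lem:Mixing} holds for
$A=\beta J$ with
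\[
q=C_1\big(1+(4C_0+2)\log n\big)\enspace.
\]
Domination and sparsity give $|A_{uv}|\leq\sqrt{\Lambda_u\Lambda_v}\leq C_0\log n$, so
$a\leq C_0n^2\log n$. Lemma~\ref{lem:Mixing} now gives $\Tmix\leq n^{C}$ for all $h$, with $C$
depending only on $\varepsilon$.\hfill$\Box$

\section{Existence of Vertex Weights - Proof of Theorem~\ref{thm:Weights}}\label{sec:WeightsProof}

We first express sparsity as a convex constraint. Let $\cF$ be the family of vectors
\[
\frac{\mathbf{1}_S}{\log n}\qquad\text{and}\qquad\frac{\mathbf{1}_{N[P]}}{\sqrt{\Delta}\,\log n}\enspace,
\]
where $P$ is an $m$-walk and $S\subseteq P$ is separated. Since $m-1<\log n/\log\Delta$, for large
$\Delta$ we have
\begin{align}\label{eq:CountF}
|\cF|\leq n\,(\Delta^2+1)^{m-1}(2^m+1)\leq n^5\enspace.
\end{align}
For $y,p\in\R^V_{\geq0}$, define
\[
\|y\|_{\cF}=\max_{\pi\in\cF}\langle\pi,y\rangle,\qquad
\cY=\{y\in\R^V_{\geq0}:\|y\|_{\cF}\leq1\},\qquad
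\Phi(p)=\max_{y\in\cY}\langle p,y\rangle\enspace.
\]
The set $\cY$ is convex and compact. The function $\Phi$ is continuous, monotone, positively
homogeneous, and positive for $p\neq0$. Also, $\langle p,y\rangle\leq\Phi(p)\,\|y\|_{\cF}$.

\begin{proposition}\label{prop:Forms}
For any $\eta\in(0,1)$ there exist $C_2,\Delta_0$ such that for $\Delta\geq\Delta_0$, with probability
at least $1-1/n$,
\[
|\langle x,Jx\rangle|\leq(2+\eta)\sqrt{\Delta}\,|x|^2+C_2\,\Phi(x^2)\qquad\forall\,x\in\R^V\enspace.
\]
\end{proposition}

\begin{proposition}\label{prop:Factor}
For any $\eta\in(0,1)$ there exists $T=T(\eta)$ such that the following is true. Let $\lambda,C_2>0$,
and let $J$ be a symmetric matrix with $|\langle x,Jx\rangle|\leq\lambda|x|^2+C_2\Phi(x^2)$ for all
$x$. Then there is $y\in\cY$ such that $(1+\eta)\big(\lambda\Id+2T^2C_2\,\diag(y)\big)$ dominates $J$.
\end{proposition}

\begin{proof}[Proof of Theorem~\ref{thm:Weights}]
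Apply the two propositions with $\eta=\varepsilon/8$ and $\lambda=(2+\eta)\sqrt{\Delta}$, and let
$C_3=T^2C_2$. We have
$\frac14(1-\varepsilon)(1+\eta)(2+\eta)\leq(1-\varepsilon)(\frac12+\eta)\leq\theta-\varepsilon/8$.
Hence, $\frac{1-\varepsilon}{4\sqrt{\Delta}}J$ is dominated by the $\theta$-weighting
\[
\Lambda_v=\max\big\{\theta,\ \theta-\varepsilon/8+C_3\,y_v/\sqrt{\Delta}\big\}\enspace.
\]
If $v$ is heavy, then $C_3y_v/\sqrt{\Delta}>\varepsilon/8$, and so
$\Lambda_v\leq(5C_3/\varepsilon)\,y_v/\sqrt{\Delta}$. Since $\|y\|_{\cF}\leq1$, the weighting is
$C_0$-sparse with $C_0=5C_3/\varepsilon$.
\end{proof}

\subsection{Proof of Proposition~\ref{prop:Forms}}
Let $B$ be the adjacency matrix of $G$. Let $B^-$ be its negative part in the spectral sense, so that
$B^-\succeq0$ and $B^-\succeq-B$. Let $g,g'$ be independent standard Gaussian vectors in $\R^V$, and
set
\[
Z=(B^-)^{1/2}g',\qquad\xi_v=\sqrt{\Delta}+\frac{(Bg^2)_v}{\sqrt{\Delta}}+Z_v,\qquad
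\lambda=(2+\eta)\sqrt{\Delta}\enspace.
\]

\begin{lemma}\label{lem:Compare}
For every compact $\mathcal{X}\subset\R^V$ and every continuous $f:\mathcal{X}\to\R$, we have
\[
\Exp\max_{x\in\mathcal{X}}\big\{\langle x,Jx\rangle-f(x)\big\}\leq
\Exp\max_{x\in\mathcal{X}}\big\{\langle x^2,\xi\rangle-f(x)\big\}\enspace.
\]
\end{lemma}

\begin{lemma}\label{lem:Tail}
There exists $C_4=C_4(\eta)$ such that, for $\Delta\geq\Delta_0(\eta)$ and all $s\geq0$,
\[
\Pr\big[\|(\xi-\lambda\mathbf{1})_+\|_{\cF}>C_4(1+s)\big]\leq n^{5-s}\enspace.
\]
\end{lemma}

\begin{proof}[Proof of Proposition~\ref{prop:Forms}]
Let $\mathcal{X}=\{x:\Phi(x^2)\leq1\}$, which is compact and contains $0$. Let $t=9C_4$ and
\[
\Xi=\max_{x\in\mathcal{X}}\big\{\langle x,Jx\rangle-\lambda|x|^2-t\,\Phi(x^2)\big\}\geq0\enspace.
\]
We have $\langle x^2,\xi\rangle-\lambda|x|^2\leq\Phi(x^2)\,\|(\xi-\lambda\mathbf{1})_+\|_{\cF}$. Thus,
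Lemmas~\ref{lem:Compare} and~\ref{lem:Tail} give
\[
\Exp[\Xi]\leq\Exp\big[\big(\|(\xi-\lambda\mathbf{1})_+\|_{\cF}-t\big)_+\big]
\leq C_4\int_8^\infty n^{5-s}\,ds\leq\frac1{2n}\enspace,
\]
because $n\geq\Delta_0$ is large. So $\Xi\leq1$ with probability at least $1-\frac1{2n}$. On this
event, $\langle x,Jx\rangle\leq\lambda|x|^2+(t+1)\Phi(x^2)$ whenever $\Phi(x^2)=1$, and then for all
$x$ by homogeneity. The same applies to $-J$, whose couplings are also Gaussian-dominated. The
proposition follows with $C_2=t+1$.
\end{proof}

\begin{proof}[Proof of Lemma~\ref{lem:Compare}]
The maximum on the left is convex in each coupling. Replacing the couplings one at a time, we may
assume that they are standard Gaussians.

We use the Sudakov--Fernique inequality \cite[Theorem 2.2.3]{AT}. It states that if two bounded
Gaussian processes have the same mean function, and each increment of the first has variance at most
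that of the corresponding increment of the second, then the expected supremum of the first is at most
that of the second. We compare $\langle x,Jx\rangle-f(x)$ with $\Upsilon_x-f(x)$, where
\[
\Upsilon_x=2\sum\nolimits_vg_v\,x_v\sqrt{(Bx^2)_v}+\langle x^2,Z\rangle\enspace.
\]
The comparison of the increments is due to van Handel \cite{vH}; we include the calculation. Fix
$x,x'$. Let $p=x^2$, $p'=(x')^2$, $r_v=x_vx'_v$ and $z=(x-x')^2=p+p'-2r$. Also, let
$a_v=\sqrt{(Bp)_v}$ and $a'_v=\sqrt{(Bp')_v}$. Then
\begin{align*}
\Var\big(\langle x,Jx\rangle-\langle x',Jx'\rangle\big)
&=2\langle p,Bp\rangle+2\langle p',Bp'\rangle-4\langle r,Br\rangle\enspace,\\
\Var(\Upsilon_x-\Upsilon_{x'})
&\geq4\langle p,Bp\rangle+4\langle p',Bp'\rangle-8\sum\nolimits_vr_va_va'_v
-\langle p-p',B(p-p')\rangle\enspace,
\end{align*}
where the second line uses $B^-\succeq-B$. The second variance minus the first is at least
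\[
\langle p+p',B(p+p')\rangle+4\langle r,Br\rangle-8\sum\nolimits_vr_va_va'_v
=\langle z,Bz\rangle+4\sum\nolimits_vr_v(a_v-a'_v)^2\enspace.
\]
This is non-negative, since $4r_v\geq-z_v$ and, by the triangle inequality, $(a_v-a'_v)^2\leq(Bz)_v$.

Finally, $2g_vx_va_v\leq\sqrt{\Delta}\,p_v+g_v^2(Bp)_v/\sqrt{\Delta}$. Summing over $v$ and using the
symmetry of $B$, we get $\Upsilon_x\leq\langle x^2,\xi\rangle$.
\end{proof}

\begin{proof}[Proof of Lemma~\ref{lem:Tail}]
Let $\rho_v=\sqrt{(Bg^2)_v}$, the norm of $g$ restricted to the $G$-neighbours of $v$. Set
\[
\zeta_v=\big(\rho_v-(1+\eta/8)\sqrt{\Delta}\big)_+,\qquad
\zeta'_v=\big(Z_v-\eta\sqrt{\Delta}/4\big)_+\enspace.
\]
We have $\xi_v-\lambda=\big(\rho_v^2-(1+\eta/2)\Delta\big)/\sqrt{\Delta}+\big(Z_v-\eta\sqrt{\Delta}/2\big)$.
If the first summand is positive, then $\zeta_v\geq c(\eta)\rho_v$ for some $c(\eta)>0$, because
$(1+\eta/8)^2<1+\eta/2$. If the second is positive, then it is at most $\zeta'_v$, and
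$\zeta'_v\geq\eta\sqrt{\Delta}/4$. Hence, there is $C_5=C_5(\eta)$ such that for every
$U\subseteq V$,
\begin{align}\label{eq:Excess}
\sum_{v\in U}(\xi_v-\lambda)_+\leq\frac{C_5}{\sqrt{\Delta}}\,F_U^2,\qquad\text{where}\quad
F_U=\Big(\sum_{v\in U}\zeta_v^2+(\zeta'_v)^2\Big)^{1/2}\enspace.
\end{align}

As a function of $(g,g')$, the quantity $F_U$ is Lipschitz, and its squared Lipschitz constant is at
most $\max\{\max_u(B\mathbf{1}_U)_u,\ \|B^-_{UU}\|_2\}$. Here $B^-_{UU}$ is the principal submatrix on
$U$. This bound is always at most $\Delta$. If $U$ is separated, then $(B\mathbf{1}_U)_u\leq1$, and
$(B^2)_{UU}$ is diagonal with entries at most $\Delta$. Since
$B^-\preceq(B^2+\Delta\Id)/(2\sqrt{\Delta})$, in this case the bound is at most $\sqrt{\Delta}$. In
particular, $\Var(Z_v)\leq\sqrt{\Delta}$.

The function $\rho_v$ is $1$-Lipschitz and $\Exp[\rho_v]\leq\sqrt{\Delta}$. So, for $s\geq0$,
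\[
\Pr[\zeta_v>s]\leq e^{-(\eta\sqrt{\Delta}/8+s)^2/2},\qquad
\Pr[\zeta'_v>s]\leq e^{-(\eta\sqrt{\Delta}/4+s)^2/(2\sqrt{\Delta})}\enspace.
\]
For large $\Delta$, this gives $\Exp[\zeta_v^2+(\zeta'_v)^2]\leq\Delta^{-3}$. The support $U$ of any
vector in $\cF$ has size at most $m(\Delta^2+1)\leq\Delta^3\log n$, and so $\Exp[F_U^2]\leq\log n$.

Let $\kappa=\sqrt{\Delta}$ for the vectors of the first type in $\cF$, and $\kappa=\Delta$ for those of
the second. By Gaussian concentration, $F_U\leq\sqrt{\log n}+\sqrt{2\kappa s\log n}$ with probability
at least $1-n^{-s}$. In that case $F_U^2\leq4(1+s)\kappa\log n$. For both types, the vector is
$\sqrt{\Delta}\,\mathbf{1}_U/(\kappa\log n)$. The lemma follows from \eqref{eq:Excess},
\eqref{eq:CountF} and a union bound, with $C_4=4C_5$.
\end{proof}

\subsection{Proof of Proposition~\ref{prop:Factor}}
We adapt the classical truncation proof of Grothendieck's inequality. Choose $T$ so that
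$\delta=\Exp[(|g|-T)_+^2]^{1/2}\leq\eta/8$, for a standard Gaussian $g$. Let
\[
F(p)=\lambda\sum\nolimits_vp_v+T^2C_2\,\Phi(p),\qquad
\varrho=\max\left\{\frac{|\tr(JX)|}{F(\diag X)}:X\succeq0,\ \tr X=1\right\}<\infty\enspace.
\]
The function $F$ is monotone and homogeneous. Suppose that $a,b$ are random vectors with
$\Exp[a_v^2],\Exp[b_v^2]\leq p_v$ for all $v$. Applying the definition of $\varrho$ to the second
moment matrices of $a\pm b$, we get
\begin{align}\label{eq:Polar}
|\Exp\langle a,Jb\rangle|
=\tfrac14\big|\Exp\langle a+b,J(a+b)\rangle-\Exp\langle a-b,J(a-b)\rangle\big|\leq2\varrho F(p)\enspace.
\end{align}

Let $X$ attain $\varrho$, let $p=\diag X$, and let $x$ be a centred Gaussian vector with covariance
$X$. Let $\bar x_v$ be the point of $[-T\sqrt{p_v},T\sqrt{p_v}]$ nearest to $x_v$. Then
$\Exp|\bar x|^2\leq\sum_vp_v$ and $\bar x^2\leq T^2p$. So the hypothesis on $J$ gives
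$\Exp|\langle\bar x,J\bar x\rangle|\leq F(p)$. Moreover, $\Exp[(x_v-\bar x_v)^2]\leq\delta^2p_v$ and
$\Exp[(x_v+\bar x_v)^2]\leq4p_v$. By \eqref{eq:Polar},
\[
\varrho F(p)=|\Exp\langle x,Jx\rangle|
\leq\Exp|\langle\bar x,J\bar x\rangle|+|\Exp\langle x-\bar x,J(x+\bar x)\rangle|
\leq(1+4\delta\varrho)F(p)\enspace.
\]
Therefore $\varrho\leq(1-\eta/2)^{-1}\leq1+\eta$. For each choice of sign, this says that
\[
\max_{X\succeq0,\ \tr X=1}\ \min_{y\in\cY}\
\tr\Big(X\big[\pm J-(1+\eta)\big(\lambda\Id+T^2C_2\,\diag(y)\big)\big]\Big)\leq0\enspace.
\]
The expression is affine in each argument, and both sets are convex and compact. By the minimax
theorem there are $y^\pm\in\cY$ with $\pm J\preceq(1+\eta)(\lambda\Id+T^2C_2\,\diag(y^\pm))$. We take
$y=(y^++y^-)/2$.\hfill$\Box$

\section{Bounds for the Covariance Matrix - Proof of Theorem~\ref{thm:Cov}}\label{sec:CovProof}

We fix the constants
\[
\gamma=\tfrac14\left(\tfrac14-\theta^2\right)<\tfrac1{16},\qquad\alpha=\sqrt{\gamma}/2,\qquad
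R=\alpha^{-1}\log(288/\gamma^4)\enspace.
\]

\subsection{Continuous Variables}
Let $L$ and $H$ be the sets of light and heavy vertices. Domination gives $\|A_{LL}\|_2\leq\theta$. So
the matrix $M=A_{LL}+\frac12\Id$ satisfies $0\prec M\prec\Id$ and $M-M^2\succeq4\gamma\Id$. For
$\varphi\in\R^L$, $\tau\in\{\pm1\}^H$ and $h\in\R^V$, let
\begin{align}\label{eq:Energy}
\Psi_0(\varphi,\tau,h)=\tfrac12\langle\varphi,M\varphi\rangle
-\sum_{v\in L}\log\cosh\big((M\varphi+A_{LH}\tau)_v+\sqrt{\theta}\,h_v\big)
-\tfrac12\langle\tau,A_{HH}\tau\rangle-\sum_{v\in H}\sqrt{\Lambda_v}\,h_v\tau_v\enspace.
\end{align}
Let $\Psi_\infty(h)=-\log\sum_\tau\int e^{-\Psi_0}d\varphi$. For $\sigma\in\{\pm1\}^L$, the integral of
$\exp(-\frac12\langle\varphi,M\varphi\rangle+\langle M\varphi,\sigma\rangle)$ is a constant multiple of
$\exp(\frac12\langle\sigma,A_{LL}\sigma\rangle)$. Hence, up to an additive constant, $-\Psi_\infty(h)$
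is the logarithm of the partition function of $\mu_{A,\Lambda^{1/2}h}$. It follows that
\begin{align}\label{eq:HessIsCov}
\nabla^2\Psi_\infty(h)=-\Lambda^{1/2}\,\Cov(A,\Lambda^{1/2}h)\,\Lambda^{1/2}\enspace.
\end{align}

We pass from $\Psi_0$ to $\Psi_\infty$ in stages. Define $\Psi_k$ by letting $e^{-\Psi_k}$ be the
result of integrating $e^{-\Psi_0}$ over $\varphi_v$ for $v\in X_k\cap L$, and summing over $\tau_v$
for $v\in X_k\cap H$. The variables $h_v$ are never integrated. Gradients and Hessians are taken with
respect to the remaining $\varphi$-variables together with $h$. All these functions are smooth, and
the Gaussian factor in $e^{-\Psi_0}$ justifies differentiation under the integral sign.

Let $\sL$ be the diagonal matrix with entry $2\gamma$ at each $\varphi$-variable and $-1/(2\gamma)$ at
each $h$-variable.

\begin{definition}\label{def:Regular}
A function $\Psi$ is \emph{$(\delta,p)$-regular} if $\nabla^2\Psi=\sS-\sP$ for continuous symmetric
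matrix-valued functions $\sS,\sP$ such that, at every point,
\[
\sL-\delta\Id\preceq\sS\preceq(1+\delta)\Id,\qquad0\preceq\sP\preceq p\,\Id\enspace,
\]
and $\sP$ vanishes outside the $(h,h)$ block.
\end{definition}

If $\delta\leq\gamma$, then $\|\sS\|_2\leq1/\gamma$, and the $(\varphi,\varphi)$ block of $\sS$ lies
between $\gamma\Id$ and $2\Id$. Note that the rows of $\nabla^2\Psi$ indexed by $\varphi$ are rows of
$\sS$. So they are bounded however large $p$ is.

\begin{proposition}\label{prop:Induction}
For $0\leq k\leq\ell$, the function $\Psi_k$ is $(\delta_k,p_k)$-regular, where
\[
\delta_k=\gamma(1-2^{-k})\qquad\text{and}\qquad p_k=41\gamma^{-4}\sum\nolimits_{j<k}W_j\enspace.
\]
\end{proposition}

\begin{lemma}\label{lem:BL}
Let $\Psi$ be $(\delta,p)$-regular with $\delta\leq\gamma$, and let $x$ be any subset of its
$\varphi$-variables. Then $\widetilde\Psi=-\log\int e^{-\Psi}dx$ is $(\delta,p)$-regular.
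\end{lemma}

\begin{proof}
Let $z$ denote the other continuous variables. With expectations under the density proportional to
$e^{-\Psi}$ in $x$, we have
\[
\nabla^2\widetilde\Psi=\widetilde\sS-\Exp[\sP_{zz}],\qquad\text{where}\quad
\widetilde\sS=\Exp[\sS_{zz}]-\Cov(\nabla_z\Psi)\enspace.
\]
Clearly $\widetilde\sS\preceq(1+\delta)\Id$. The Brascamp--Lieb inequality \cite[Theorem 4.1]{BL}
states that, for strictly convex $\Psi$, we have
$\Var(f)\leq\Exp\langle\nabla_xf,(\nabla_x^2\Psi)^{-1}\nabla_xf\rangle$. Taking
$f=\langle a,\nabla_z\Psi\rangle$, we obtain
\[
\langle a,\widetilde\sS a\rangle
\geq\Exp\langle a,(\sS_{zz}-\sS_{zx}\sS_{xx}^{-1}\sS_{xz})a\rangle
=\Exp\min_b\langle(b,a),\sS(b,a)\rangle\geq\langle a,(\sL-\delta\Id)a\rangle\enspace.
\]
The last step uses that the entries of $\sL-\delta\Id$ at the $x$-variables are positive.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:Cov}]
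Every heavy vertex lies in $X_\ell$. So $\Psi_\infty$ is obtained from $\Psi_\ell$ by integrating the
remaining $\varphi$-variables. By Proposition~\ref{prop:Induction} and Lemma~\ref{lem:BL}, it is
$(\gamma,41\gamma^{-4}W)$-regular. Hence, $\|\nabla^2\Psi_\infty\|_2\leq\gamma^{-1}+41\gamma^{-4}W$.
The theorem follows from \eqref{eq:HessIsCov}, as $\Lambda^{1/2}h$ ranges over $\R^V$.
\end{proof}

\subsection{Proof of Proposition~\ref{prop:Induction}}
We use induction on $k$. The Hessian form of $\Psi_0$ in a direction $(a,c)\in\R^L\times\R^V$ is at
most $\langle a,Ma\rangle\leq|a|^2$. It is at least
\[
\langle a,Ma\rangle-|Ma+\sqrt{\theta}\,c_L|^2
\geq\langle a,(M-(1+2\gamma)M^2)a\rangle-\theta\Big(1+\frac1{2\gamma}\Big)|c|^2
\geq2\gamma|a|^2-\frac{|c|^2}{2\gamma}\enspace.
\]
So $\Psi_0$ is $(0,0)$-regular.

Suppose now that $\Psi_k$ is $(\delta_k,p_k)$-regular. We say that the variables $\varphi_v,\tau_v,h_v$
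are \emph{located} at $v$. The function $\Psi_0$ is a sum of \emph{original terms}, each of which has
its variables located in a closed neighbourhood of $G$, and hence in a clique of $\Gamma$. So the
integral that defines $\Psi_k$ factorises over the components of $X_k$. Thus, $\Psi_k$ is the sum of
the original terms that involve no integrated variable, and of one term for each component $Y$ of
$X_k$, whose variables are located in $N[Y]$.

\begin{claim}\label{claim:Local}
Let $K$ be a core of level $k$, let $Q=Q(K)$, and let $\psi=\min\{\dist_{X_k}(K,\cdot),\,r_k+1\}$.
\begin{enumerate}[(a)]
\item If variables located at $u$ and $v$ occur in the same term of $\Psi_k$, then
$|\psi(u)-\psi(v)|\leq1$.
\item A term of $\Psi_k$ with a variable located in $Q$ has all its variables located in $N[Q]$.
\item The heavy vertices of $Q\setminus X_k$ are those of $K$, and the spins $\tau_K$ occur only in
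original terms.
\end{enumerate}
\end{claim}

\begin{proof}
For original terms, (a) and (b) hold because the locations form a clique. For the term of a component
$Y$, part (a) follows from \eqref{eq:PsiComp}. If $N[Y]$ meets $Q$, then \eqref{eq:PsiComp} gives
$Y\subseteq Q$, which proves (b). For (c), the cores of lower level lie in $X_k$, and all other cores
avoid $Q$ by conditions \eqref{itm:Disjoint} and \eqref{itm:Higher} of Definition~\ref{def:Partition}.
Condition \eqref{itm:Higher}, applied at the lower levels, gives $N[K]\cap X_k=\emptyset$. So $K$ meets
no set $N[Y]$.
\end{proof}

Let $x$ be the collection of $\varphi$-variables located in $X_{k+1}\setminus X_k$, and let $z$ be the
other continuous variables of $\Psi_k$. By Lemma~\ref{lem:BL}, the function
$\widetilde\Psi(z,\tau)=-\log\int e^{-\Psi_k}dx$ is $(\delta_k,p_k)$-regular. It remains to sum over
the spins of the cores of level $k$. The next lemma says that a core has a bounded effect on the
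$h$-derivatives, and that the buffer hides it from the $\varphi$-derivatives.

\begin{lemma}\label{lem:Buffer}
Let $K$ be a core of level $k$, and let $\tau,\tau'$ differ only on $K$. For any $z$, let
$\omega=\nabla\widetilde\Psi(z,\tau)-\nabla\widetilde\Psi(z,\tau')$, and let $\omega^\varphi$ be its
restriction to the $\varphi$-variables. Then
\[
|\omega|\leq9\gamma^{-2}\sqrt{w(K)}\qquad\text{and}\qquad
|\omega^\varphi|\leq16\gamma^{-1}e^{-\alpha r_k}\sqrt{w(K)}\enspace.
\]
\end{lemma}

We prove Lemma~\ref{lem:Buffer} in Section~\ref{sec:Buffer}. First, we complete the induction.

By Claim~\ref{claim:Local}(b),(c) and condition \eqref{itm:Disjoint}, the integral over $x$ factorises
over the blocks of level $k$. That is,
\[
\widetilde\Psi=\Psi_{\rm rest}+\sum\nolimits_{K\text{ of level }k}\widetilde\Psi_K\enspace,
\]
where $\Psi_{\rm rest}$ does not involve the spins of level $k$, and $\widetilde\Psi_K$ involves only
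variables located in $N[Q(K)]$. Fix $z$ and the spins of higher levels, and give the spins of level
$k$ the law proportional to $e^{-\widetilde\Psi}$. Under this law the vectors $\tau_K$ are
independent. So
\begin{align}\label{eq:SumSpins}
\nabla^2\Psi_{k+1}=\Exp[\nabla^2\widetilde\Psi]-\sum\nolimits_K\Cov(\nabla\widetilde\Psi_K)\enspace.
\end{align}
The matrices in the sum are supported on pairwise disjoint sets of variables. Each of them equals
$\frac12\Exp[\omega\omega^\top]$, with $\omega$ as in Lemma~\ref{lem:Buffer} for two independent
copies of $\tau_K$.

Write the sum in \eqref{eq:SumSpins} as $\sP'+\sS'$, where $\sP'\succeq0$ is its $(h,h)$ block. Removing
the $(h,h)$ block from $\omega\omega^\top$ leaves a matrix of norm at most
$2|\omega^\varphi|\,|\omega|$. Since the supports are disjoint, Lemma~\ref{lem:Buffer} gives
\[
\|\sP'\|_2\leq41\gamma^{-4}W_k\qquad\text{and}\qquad
\|\sS'\|_2\leq144\gamma^{-3}e^{-\alpha r_k}W_k\enspace.
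\]
Condition \eqref{itm:Deep} and the choice of $R$ give
$e^{-\alpha r_k}\leq(\gamma^4/288)^{k+1}(1+W_k)^{-1}$. Therefore
$\|\sS'\|_2\leq\gamma2^{-k-1}=\delta_{k+1}-\delta_k$. Let
$\nabla^2\widetilde\Psi=\widetilde\sS-\widetilde\sP$ be the decomposition of
Definition~\ref{def:Regular}. Then the matrices $\Exp[\widetilde\sS]-\sS'$ and
$\Exp[\widetilde\sP]+\sP'$ show that $\Psi_{k+1}$ is $(\delta_{k+1},p_{k+1})$-regular.\hfill$\Box$

\subsection{Proof of Lemma~\ref{lem:Buffer}}\label{sec:Buffer}
Write $w=w(K)$, let $\psi$ be as in Claim~\ref{claim:Local}, and suppress $z$ from the notation. Let
\[
b(x)=\nabla\Psi_k(x,\tau)-\nabla\Psi_k(x,\tau')\enspace,
\]
where the gradient is in both $x$ and $z$. By Claim~\ref{claim:Local}(c), we can read $b$ off
\eqref{eq:Energy}. It is supported on variables located in $N[K]$. Domination gives
$|A_{LH}(\tau-\tau')|^2\leq\theta\,|\Lambda^{1/2}(\tau-\tau')|^2\leq4\theta w$. Since $\tanh$ is
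$1$-Lipschitz and $\|M\|_2\leq1$, we get
\begin{align}\label{eq:Force}
|b(x)|^2\leq(1+\theta)\cdot4\theta w+4w\leq9w\enspace.
\end{align}

Let $\sD$ be the diagonal matrix on the $x$-variables with entries $\sD_{vv}=e^{\alpha\psi(v)}$.
Consider any average $\bar\sS$ of $(x,x)$ blocks of Hessians of $\Psi_k$. It lies between $\gamma\Id$
and $2\Id$. By Claim~\ref{claim:Local}(a), $\bar\sS_{uv}=0$ when $|\psi(u)-\psi(v)|>1$. Hence, with
$\Sigma=\diag((-1)^{\psi(v)})$, the symmetric part of $\sD\bar\sS\sD^{-1}$ is
\begin{align}\label{eq:Conjugate}
\bar\sS+(\cosh\alpha-1)\cdot\tfrac12(\bar\sS-\Sigma\bar\sS\Sigma)\ \succeq\ (\gamma-2\alpha^2)\Id
=\tfrac{\gamma}{2}\,\Id\enspace.
\end{align}

Run the Langevin diffusions
\[
dx_t=-\nabla_x\Psi_k(x_t,\tau)\,dt+\sqrt2\,d\mathsf{B}_t,\qquad
dx'_t=-\nabla_x\Psi_k(x'_t,\tau')\,dt+\sqrt2\,d\mathsf{B}_t
\]
from the same point and with the same Brownian motion. The difference $y_t=x_t-x'_t$ solves
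$\dot y_t=-\bar\sS_ty_t-b^x(x'_t)$. Here $\bar\sS_t$ is an average as above, and $b^x$ is the
restriction of $b$ to the $x$-variables. Since $\psi\leq1$ on $N[K]$, \eqref{eq:Force} gives
$|\sD b^x|\leq3e^\alpha\sqrt w\leq4\sqrt w$. By \eqref{eq:Conjugate},
\[
\frac12\frac{d}{dt}|\sD y_t|^2\leq-\frac{\gamma}{2}|\sD y_t|^2+4\sqrt w\,|\sD y_t|\enspace.
\]
So $|\sD y_t|\leq8\sqrt w/\gamma$ for all $t$. Both potentials are strongly convex with bounded
Hessian, so each diffusion converges in law to its stationary distribution. Taking a subsequential
limit of the joint laws, we obtain a coupling $(x,x')$ of the densities proportional to
$e^{-\Psi_k(\cdot,\tau)}$ and $e^{-\Psi_k(\cdot,\tau')}$ such that
\begin{align}\label{eq:Coupling}
|\sD(x-x')|\leq8\sqrt w/\gamma\qquad\text{almost surely}\enspace.
\end{align}

Under this coupling,
\[
\omega=\Exp\big[\nabla_z\Psi_k(x,\tau)-\nabla_z\Psi_k(x',\tau')\big]
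=\Exp\big[\bar\sS_{zx}(x-x')\big]+\Exp\big[b^z(x')\big]\enspace,
\]
where $\bar\sS_{zx}$ is the average of the $(z,x)$ block of $\nabla^2\Psi_k(\cdot,\tau)$ over the
segment from $x'$ to $x$. By regularity, $\|\bar\sS_{zx}\|_2\leq1/\gamma$. As $\sD\succeq\Id$, we get
$|\omega|\leq8\gamma^{-2}\sqrt w+3\sqrt w\leq9\gamma^{-2}\sqrt w$.

The $\varphi$-variables in $z$ are located outside $Q(K)$, where $\psi=r_k+1$. The vector $b$ vanishes
at these variables, since $N[K]\subseteq Q(K)$. The corresponding rows of $\bar\sS_{zx}$ form a matrix
of norm at most $2$. By Claim~\ref{claim:Local}(a), its non-zero columns are located at vertices with
$\psi\geq r_k$. Thus, \eqref{eq:Coupling} gives
$|\omega^\varphi|\leq2e^{-\alpha r_k}\cdot8\sqrt w/\gamma$.\hfill$\Box$

\section{Existence of Block Partition - Proof of Theorem~\ref{thm:Partition}}\label{sec:PartitionProof}

We may assume that there is a heavy vertex. Scan the heavy vertices in order of non-increasing weight,
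and add a vertex to a set $\cI$ if none of its neighbours has been added already. Then $\cI$ is
separated. Each heavy vertex $v$ has a vertex of $\cI$ in $N[\{v\}]$ with weight at least $\Lambda_v$.
We fix one such vertex and call it the \emph{representative} of $v$. The \emph{mass} of
$U\subseteq V$ is
\[
s(U)=4\,w(U\cap\cI)\enspace.
\]
Since $\theta>\frac14$, a set that meets $\cI$ has mass at least $1$.

Call $\cT\supseteq\cI$ a \emph{skeleton} if each component $U$ of $\cT$ satisfies
\begin{align}\label{eq:Skeleton}
|U|\leq\Delta^{1/4}\big(3s(U)-2\sqrt{s(U)}\big)\enspace.
\end{align}
In particular, every component meets $\cI$. The set $\cI$ is itself a skeleton, as its components are
single vertices. Let $\cT$ be a skeleton that is maximal under inclusion.

Give length $0$ to the edges of $\Gamma$ with both ends in $\cT$, and length $1$ to all other edges.
Let $d_{\cT}$ be the resulting pseudo-metric. Each component of $\cT$ has $d_{\cT}$-diameter $0$.

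\begin{lemma}\label{lem:Far}
Distinct components $U,U'$ of $\cT$ satisfy $d_{\cT}(U,U')>\Delta^{1/4}\sqrt{\min\{s(U),s(U')\}}$.
\end{lemma}

\begin{proof}
Suppose not, and let $s=s(U)\leq s'=s(U')$. Then some path from $U$ to $U'$ has at most
$\Delta^{1/4}\sqrt s$ vertices outside $\cT$. It has at least one, because $U$ and $U'$ are distinct
components. Add these vertices to $\cT$. They merge $U$, $U'$, and possibly further components, into
one component $U^*$, whose mass is the sum of the merged masses. All other components are unchanged.
We have
\[
\sqrt s+\sqrt{s'}-\sqrt{s+s'}\geq(2-\sqrt2)\sqrt s\geq\tfrac12\sqrt s\enspace.
\]
Together with the subadditivity of the square root, this shows that the right side of
\eqref{eq:Skeleton} for $U^*$ exceeds the sum of the right sides for the merged components by at least
$\Delta^{1/4}\sqrt s$. So $U^*$ satisfies \eqref{eq:Skeleton}, which contradicts maximality.
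\end{proof}

\begin{lemma}\label{lem:Small}
For $\Delta\geq\Delta_0(C_0)$, every component $U$ of $\cT$ satisfies $s(U)\leq\log n$ and
$w(N[U])\leq2C_0\log n$.
\end{lemma}

\begin{proof}
By traversing a spanning tree, we can cover $U$ with $\lceil2|U|/m\rceil$ many $m$-walks. By
Definition~\ref{def:Weights}(a), each has mass at most $4C_0(\log n)/\sqrt{\Delta}$. If $|U|>m$, then
\eqref{eq:Skeleton} gives
\[
|U|\leq3\Delta^{1/4}\cdot\frac{3|U|}{m}\cdot\frac{4C_0\log n}{\sqrt{\Delta}}
\leq\frac{36\,C_0\log\Delta}{\Delta^{1/4}}\,|U|\enspace,
\]
which is false for large $\Delta$. So two walks cover $U$, and both bounds follow from sparsity.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:Partition}]
For each component $U$ of $\cT$, let the core $K(U)$ consist of the heavy vertices whose
representatives lie in $U$. The cores partition the heavy vertices, and $K(U)\subseteq N[U]$. A vertex
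represents at most $\Delta^2+1$ vertices, none of larger weight. With Lemma~\ref{lem:Small}, this gives
\begin{align}\label{eq:CoreWeight}
w(K(U))\leq\min\{\Delta^2s(U),\ 2C_0\log n\}\enspace.
\end{align}
Let $s_k=\Delta^{2^k-1}$. Give $K(U)$ level $k$ if $s_k\leq s(U)<s_{k+1}$, and let $\ell-1$ be the
largest level that occurs. Set $r_k=\lceil5R\,2^k\log\Delta\rceil$.

\subsubsection*{The cost and condition \eqref{itm:Deep}}
By \eqref{eq:CoreWeight}, $W_k\leq\Delta^2s_{k+1}\leq s_{k+2}$. By Lemma~\ref{lem:Small},
$s_{\ell-1}\leq\log n$. So the levels $k\leq\ell-3$ contribute at most
$\sum_{j\leq\ell-1}s_j\leq2\log n$ to the cost. The top two levels contribute at most $2C_0\log n$
each. Hence, the cost is at most $(4C_0+2)\log n$. Also, $1+W_k\leq\Delta^{2^{k+2}}$, so
$k+1+\log(1+W_k)\leq5\cdot2^k\log\Delta$. This proves condition \eqref{itm:Deep}.

\subsubsection*{Conditions \eqref{itm:Disjoint} and \eqref{itm:Higher}}
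Let $a_0=1$ and $a_{k+1}=8r_ka_k$. If $\Delta\geq\Delta_0(R)$, then for all $k\geq0$,
\[
\log a_{k+1}\leq(k+1)\big(k+\log(48R\log\Delta)\big)\leq2^{k-2}\log\Delta\enspace.
\]
Since $2^{k-2}\leq\frac14+\frac12(2^k-1)$, it follows that
\begin{align}\label{eq:Scales}
a_{k+1}\leq\Delta^{1/4}\sqrt{s_k}\enspace.
\end{align}
We show by induction on $k$ that $N[Y]$ has $d_{\cT}$-diameter at most $a_k$ for every component $Y$ of
$X_k$. Along the way we verify the two conditions at level $k$. For $k=0$ there is nothing to prove
about $X_0=\emptyset$.

Let $K=K(U)$ have level $k$, and let $v\in Q(K)$. Take a path from $K$ to $v$ that attains
$\dist_{X_k}(K,v)$, and cut it at its vertices outside $X_k$. This gives at most $r_k+1$ pieces. Each
piece is a single edge, or lies in $N[Y]$ for one component $Y$ of $X_k$. By the induction hypothesis,
the ends of each piece are within $d_{\cT}$-distance $a_k$. So every vertex of $N[Q(K)]$ is within
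$d_{\cT}$-distance
\[
(r_k+1)a_k+2\leq a_{k+1}/2
\]
of $U$. For any other core $K'=K(U')$, every vertex of $N[K']$ is within $d_{\cT}$-distance
$2\leq a_{k+1}/2$ of $U'$. If $K'$ has level at least $k$, then Lemma~\ref{lem:Far} and
\eqref{eq:Scales} give $d_{\cT}(U,U')>a_{k+1}$. Conditions \eqref{itm:Disjoint} and \eqref{itm:Higher}
at level $k$ follow from the triangle inequality.

By \eqref{eq:PsiComp}, a component of $X_k$ that meets or is adjacent to $Q(K)$ is contained in
$Q(K)$. Distinct blocks of level $k$ are not adjacent, by condition \eqref{itm:Disjoint}. So each
component $Y$ of $X_{k+1}$ is a component of $X_k$, or is contained in a single block of level $k$. In
both cases $N[Y]$ has $d_{\cT}$-diameter at most $a_{k+1}$. This completes the induction.
\end{proof}

\section{Remaining Proofs}

\subsection{Proof of Theorem~\ref{thm:Lower}}
Let $a=8+8/b$, and let $k$ be the largest even integer not exceeding $2a^{-2}\log n$. By Friedman's
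theorem \cite{Friedman}, for large $k$ there is a $\Delta$-regular graph $F$ on $k$ vertices whose
second largest eigenvalue is at most $2\sqrt{\Delta-1}+1\leq\Delta/2$. Let $G$ consist of
$\lfloor n/k\rfloor$ disjoint copies of $F$, together with isolated vertices.

Let $\mathcal{A}\subseteq\R^{E(F)}$ be the set of coupling vectors such that
$|\sum_{\{u,v\}\in E(F)}J_{\{u,v\}}\sigma_u\sigma_v|\leq\sqrt{\Delta}\,k$ for every configuration
$\sigma$ on $F$. Each of these sums is Gaussian with variance $\Delta k/2$. So $\mathcal{A}$ has
probability at least $1-2^{k+1}e^{-k}\geq\frac12$. Let $j=(a/\sqrt{\Delta})\mathbf{1}$. As
$\mathcal{A}=-\mathcal{A}$, the translate $\mathcal{A}+j$ has probability
\[
e^{-|j|^2/2}\,\Exp\big[\mathbf{1}_{\mathcal{A}}\cosh\langle j,J\rangle\big]
\geq\tfrac12e^{-a^2k/4}\geq\tfrac12n^{-1/2}\enspace.
\]
Hence, with probability $1-o(1)$, the couplings of some copy of $F$ lie in $\mathcal{A}+j$.

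On this copy, the exponent in \eqref{eq:Gibbs} is at least $bk(a/2-1)$ for the all-plus configuration.
By the eigenvalue bound, it is at most $bk(a/4+1)$ for every configuration whose spins sum to zero.
The difference is $2k$. So the spins of the copy sum to zero with Gibbs probability at most
$2^ke^{-2k}\leq e^{-k}$.

Let $\Omega_+$ be the set of configurations in which this sum is positive. By symmetry, its probability
lies in $[\frac14,\frac12]$. The chain can leave $\Omega_+$ only by updating a vertex of the copy and
reaching sum zero. By reversibility, the stationary flow out of $\Omega_+$ is at most $(k/n)e^{-k}$.
For a set of probability at most $\frac12$, the mixing time is at least a quarter of its probability
divided by the flow out of it \cite[Theorem 7.4]{LP}. Thus
$\Tmix\geq ne^k/(16k)\geq n^{1+1/a^2}$ for large $n$.\hfill$\Box$

\appendix

\section{Some Standard Proofs}\label{sec:Standard}

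\subsection{Proof of Lemma~\ref{lem:Mixing}}
Let $\mu=\mu_{A,h}$ and $M=A+2\Lambda$. Then $0\prec M\preceq3\Lambda$, and $\mu_{tM,h'}=\mu_{tA,h'}$.
So the hypothesis of Fact~\ref{fact:SL} holds with $3q$ in place of $q$. For a probability measure
$\nu$ and a vertex $v$, let
\[
\mathcal{E}_v(\nu,f)=\inf\nolimits_c\ \nu\big(f\log(f/c)-f+c\big)\enspace,
\]
where $c$ ranges over positive functions that do not depend on $\sigma_v$. This is the expected
entropy of $f$ conditional on all the spins other than $\sigma_v$. As an infimum of linear functions,
it is concave in $\nu$. A product measure satisfies $\Ent_\nu(f)\leq\sum_v\mathcal{E}_v(\nu,f)$. So
Fact~\ref{fact:SL} and Jensen's inequality give
\[
\Ent_\mu(f)\leq e^{3q}\sum\nolimits_v\mathcal{E}_v(\mu,f)\enspace.
\]
If a law has density $f$ with respect to $\mu$, then updating $v$ lowers its relative entropy by
$\mathcal{E}_v(\mu,f)$. By convexity, one step of the dynamics multiplies the relative entropy by at
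most $1-e^{-3q}/n$.

It remains to bound the initial entropy independently of $h$. With probability at least $7/8$, every
vertex is chosen in the first $\lceil n\log(8n)\rceil$ steps. Condition on any sequence of chosen
vertices with this property. Whatever the past, an update at $v$ produces a given spin with
probability at most $\exp(2\sum_u|A_{uv}|)$ times the probability of that spin under $\mu_{0,h}$.
Applying this to the last update of each vertex, the law of the configuration is at most
$e^{4a}\mu_{0,h}\leq e^{6a}\mu$ pointwise. So its relative entropy is at most $6a$. After
$\lceil ne^{3q}\log(200(1+a))\rceil$ further steps, the relative entropy is at most $1/32$. By
Pinsker's inequality, the total variation distance is then at most $1/8$. Removing the conditioning
adds at most $1/8$.\hfill$\Box$

\end{document}
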